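\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\clique}{\mathrm{Clique}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tree}{\mathcal{T}}

\title{Pseudorandom graphs have no short resolution proofs of being Ramsey}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lauria, Pudl\'ak, R\"odl and Thapen showed that resolution has no short proof
that a given graph is Ramsey when vertices are named in binary, and left open
the case of the standard, unary encoding. We prove a superpolynomial lower bound
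for the unary encoding, in general daglike resolution, for \emph{every} dense
pseudorandom graph. For instance, if a regular graph on $n$ vertices has degree
$\Omega(n)$ and its other eigenvalues are at most $n^{1-\Omega(1)}$ in absolute
value, then proving any polylogarithmic bound on its clique number takes length
$n^{\Omega((\log\log n)^{1/3})}$. The proof uses nothing about the graph except
the edge densities between large sets of vertices.
\end{abstract}

\section*{Introduction}

A graph on $n$ vertices is $c$-Ramsey if all its cliques and independent sets
have fewer than $c\log n$ vertices. For $c>2$ almost every graph has this
property, yet no short certificates for it are known. A natural place to look for
them is among graphs with algebraic structure. Such a graph can imitate a random
graph and still have a simple reason for containing no large clique, and one may
hope that a SAT solver could find this reason.

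Lauria, Pudl\'ak, R\"odl and Thapen~\cite{lprt} ruled this out for one way of
writing the problem as a formula. If the members of the supposed clique or
independent set are named in binary, then resolution needs length
$n^{\Omega(\log n)}$, whatever the graph. The usual encoding is unary, with one
variable for each vertex and each position in the clique. It makes resolution
more expressive, since one clause can now talk about arbitrary sets of vertices.
For this encoding they obtained a lower bound only for treelike proofs, and left
open the problem of a superpolynomial bound in general resolution.

We solve this problem for pseudorandom graphs. We assume only that all pairs of
vertex sets of size at least $n^{1-\beta}$ have nearly the same edge density, and
that this density is bounded away from zero. Under this assumption, resolution
needs length $n^{\Omega((\log\log n)^{1/3})}$ to exclude cliques of
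polylogarithmic size, and superpolynomial length to exclude cliques of size
$2^{(\log n)^{o(1)}}$. There is no restriction on the shape of the proof and no
randomness in the graph. The theorem covers the Paley graphs. It also covers the
orthogonality graphs over $\mathbb{F}_2$, whose clique number is at most
$\log n+1$ by one line of linear algebra. It does not cover all Ramsey graphs,
and the exponent is much smaller than $\log n$ (see Section~\ref{sec:open}).

Most earlier work on the unary encoding concerns random graphs, for which the
question appears in~\cite{bgl,bglr}. There are optimal lower bounds for treelike
resolution~\cite{bgl} and regular resolution~\cite{abdlnr}, and bounds of the same
kind for a system between regular and general resolution~\cite{pang} and for
Sherali--Adams with bounded coefficients~\cite{dpr}. The bounds for general
resolution in~\cite{bis,pang} are for cliques of size $n^{\Omega(1)}$ in very
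dense random graphs. Atserias~\cite{atserias} recently proved an $n^{\Omega(K)}$
lower bound for $K$-clique in general resolution, for graphs built to encode hard
3-CNFs. Those graphs are $K$-partite, and so are far from Ramsey or pseudorandom.
See~\cite{degjr} for the binary encoding in stronger proof systems.

Our Adversary fixes and releases vertices in the manner of~\cite{lprt}. The
thresholds at which this happens are random, an idea taken from the filter lemma
in Razborov's pseudo-width method~\cite{razborov} (see also~\cite{dnrs}). That
method continues with a dimension argument. We replace it with a potential
function in the spirit of Erd\H{o}s and Selfridge~\cite{es}. The main work is to
make the potential survive an unlimited number of steps in which vertices are
forgotten, using only information about edge densities.

\medskip

Section~\ref{sec:results} contains the precise statements, the remaining open
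problems and an outline of the argument. In Section~\ref{sec:thresholds} we
describe which vertices the Adversary keeps fixed, and show that the positions he
must avoid have small total weight. In Section~\ref{sec:lower} we show that he can
avoid them for ever.

\section{Definitions and results}\label{sec:results}

A resolution refutation of a CNF $\phi$ is a sequence of clauses ending with the
empty clause. Each clause either belongs to $\phi$ or is the resolvent
$C_0\lor C_1$ of two earlier clauses $C_0\lor x$ and $C_1\lor\neg x$. We write
$L(\phi)$ for the least length of a refutation, with $L(\phi)=\infty$ if there is
none. Logarithms are to base~$2$.

Let $G$ be a graph with vertex set $V$. The formula $\clique(G,K)$ has a variable
$x^j_v$ for each \emph{index} $j\in[K]$ and each $v\in V$. Its clauses are
\begin{enumerate}
\item $\bigvee_{v\in V}x^j_v$, for each index $j$;
\item $\neg x^j_u\lor\neg x^j_v$, for each index $j$ and all $u\ne v$;
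\item $\neg x^i_u\lor\neg x^j_v$, for all indices $i\ne j$ and all non-adjacent
$u,v$, including $u=v$.
\end{enumerate}
The unary Ramsey formula $\Psi'_G$ of~\cite{lprt} has one further variable.
Setting it to true gives $\clique(G,K)$ and setting it to false gives
$\clique(\bar G,K)$, where $K=\lceil c\log n\rceil$.

For non-empty $A,B\subseteq V$, not necessarily disjoint, let $d(A,B)$ be the
fraction of pairs $(u,v)\in A\times B$ which are edges.

\begin{definition}[Uniform graph]
Let $0<\beta<1$. A graph with $n$ vertices is \emph{$\beta$-uniform} if there is
$p\in[\beta,1]$ such that
\[
|d(A,B)-p|\le \frac{p}{\log n}
\qquad\text{whenever } |A|,|B|\ge n^{1-\beta}.
\]
\end{definition}

The following theorem is proved in Sections~\ref{sec:thresholds}
and~\ref{sec:lower}.

\begin{theorem}\label{thm:main}
For every $\beta$ there is $\epsilon>0$ such that the following holds for all
large $n$. Let $G$ be any $\beta$-uniform graph with $n$ vertices, and suppose that
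\[
1\le r\le\epsilon(\log\log n)^{1/3}
\qquad\text{and}\qquad
\log K\le(\log n)^{\epsilon/r}.
\]
Then $L(\clique(G,K))>n^r$.
\end{theorem}

If $K$ is polylogarithmic we may take $r=\epsilon(\log\log n)^{1/3}$. If
$K=2^{(\log n)^{o(1)}}$ we may take $r$ to be any constant.

Suppose $H$ is a subgraph of $G$, not necessarily induced. Setting to false the
variables of the vertices outside $H$ turns $\clique(G,K)$ into a subset of the
clauses of $\clique(H,K)$. Restrictions do not lengthen refutations, so
$L(\clique(G,K))\ge L(\clique(H,K))$. This gives the result for the Ramsey formula.

\begin{corollary}
Fix $c$ and $\beta$. Let $G$ be any graph with $n$ vertices such that $G$ or
$\bar G$ has a $\beta$-uniform subgraph with at least $n^\beta$ vertices. Then
$L(\Psi'_G)\ge n^{\Omega((\log\log n)^{1/3})}$.
\end{corollary}

Uniformity follows from a bound on eigenvalues, and it tolerates adversarial
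changes to the graph.

\begin{corollary}\label{cor:eigen}
Fix $\delta>0$. Take a regular graph with $n$ vertices and degree at least
$\delta n$, whose other eigenvalues are at most $n^{1-\delta}$ in absolute value.
Let $G$ arise from it by deleting at most $n^{2-\delta}$ edges and adding any
edges. Then $L(\clique(G,K))\ge n^{\Omega((\log\log n)^{1/3})}$ for
$K\le(\log n)^{O(1)}$.
\end{corollary}

\begin{proof}
We may assume that no edges are added. Let the original degree be $pn$ and put
$\beta=\delta/3$. By the expander mixing lemma (see~\cite{ks}), in the original
graph $|d(A,B)-p|\le n^{1-\delta}/\sqrt{|A||B|}$. So if $|A|,|B|\ge n^{1-\beta}$,
then in $G$ we have $|d(A,B)-p|\le n^{-2\delta/3}+2n^{-\delta/3}$. Thus $G$ is
$\beta$-uniform for large $n$.
\end{proof}

Corollary~\ref{cor:eigen} applies to the Paley graph, whose other eigenvalues are
$(-1\pm\sqrt n)/2$. For an explicit example in which the formula is known to be
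unsatisfiable, take the $n=2^{k-1}$ vectors of odd weight in $\mathbb{F}_2^k$, and
join two of them if they are orthogonal. A clique is linearly independent, so
there is no clique of size $k+1$. The matrix $((-1)^{\langle u,v\rangle})$ has norm
at most $\sqrt{2n}$, so the graph is $\frac14$-uniform for large $n$ and
Theorem~\ref{thm:main} applies.

\subsection{Open problems}\label{sec:open}

The problem from~\cite{lprt} is not settled here for arbitrary Ramsey graphs.
Pr\"omel and R\"odl~\cite{pr} showed that every $c$-Ramsey graph has an induced
subgraph on $m\ge n^{3/4}$ vertices in which $\delta\le d(A,B)\le1-\delta$
whenever $|A|,|B|\ge m^{1-\beta}$, where $\beta,\delta>0$ depend only on $c$.
Uniformity concerns sets of the same size, but asks that these densities be nearly
equal. We need this in Corollary~\ref{cor:steps}, where the errors from almost
$\log n$ vertices are multiplied together. Is a lower bound on the densities
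enough?

The second problem is to close the gap to the brute-force upper bound
$n^{O(\log n)}$. Each of our thresholds effectively ranges over $O(\log n)$
values, and fewer than $\log n$ vertices are fixed at a time. So we do not expect
this method to go beyond $n^{O(\log\log n)}$.

\subsection{Boxes and the Adversary}\label{sec:outline}

Given a clause $C$ and an index $j$, let $R^C_j$ be the set of vertices $v$ with
the following property: if we set $x^j_v$ to true and all other $x^j_u$ to false,
then every literal of $C$ with index $j$ becomes false. We call
$R^C=(R^C_1,\dots,R^C_K)$ the \emph{box} of $C$, and the sets $R^C_j$ its
\emph{sides}. All sides of the empty clause are equal to $V$. A clause of type 1
or 2 has an empty side. A clause of type 3 has two sides $\{u\}$ and $\{v\}$, with
$u$ and $v$ not adjacent.

\begin{lemma}\label{lem:box}
Suppose $C$ is obtained by resolving on a variable with index $j$, and let
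$v\in R^C_j$. Then one premise $C'$ satisfies $v\in R^{C'}_j$ and
$R^C_i\subseteq R^{C'}_i$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Let the variable be $x^j_u$. Take the premise containing $\neg x^j_u$ if $u=v$,
and the other premise if $u\neq v$.
\end{proof}

The Adversary walks backwards through a refutation, starting from the empty
clause. At each clause he has fixed vertices for a few indices. These vertices lie
in the corresponding sides and form a clique. For every other index $j$, the side
contains at least about a $\rho_j$ fraction of the expected number of common
neighbours of this clique. Such a position is impossible at an initial clause, so
it is enough to show that he can always take another step.

The danger is that too many sides fall below their thresholds $\rho_j$ at once.
Since the thresholds are random, a given box is unlikely to have many sides just
below them. If it has many sides far below them, then few cliques fit in those
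sides, and the Adversary can try to avoid all such cliques. There are two
difficulties.

First, the sizes that matter depend on the clique as well as on the box. In the
orthogonality graph, if some of the fixed vectors add up to $z$, then no common
neighbour lies in the set $\{v:\langle z,v\rangle=1\}$. Coincidences of this kind
have only polynomially small probability, so they cannot be excluded for all
clauses of the refutation. We allow $O(r)$ of them at each clause, and fix
vertices in rounds, with a new round only after a coincidence.

Second, each new vertex must be adjacent to vertices which will later be
released, and these could steer it towards a clique that we want to avoid. We show
that this happens so rarely that its cost can be added to the potential function
itself. The potential is then obtained as a fixed point.

\subsection{Other notation}\label{sec:notation}

From now on $G$, $r$ and $K\ge2$ are as in Theorem~\ref{thm:main}, and $p$ is the
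density from the definition of uniformity. We fix a refutation of $\clique(G,K)$
of length at most $n^r$ and aim for a contradiction. The constant
$\epsilon\le\frac1{10}$ is chosen at the end of the proof of Lemma~\ref{lem:fail}.
The bounds hidden in $O(\cdot)$ and $o(\cdot)$ depend only on $\beta$, and $n$ is
assumed to be large. Put $\ell=\log\log n$ and
\begin{gather*}
s=\Big\lceil\frac{9r}{\beta}\Big\rceil,\qquad
b=\Big\lceil\frac{12r\log n}{\ell}\Big\rceil,\qquad
T=11bs,\qquad
a=\Big\lceil\frac2\beta\Big(r+1+\frac{2T\ell}{\log n}\Big)\Big\rceil,\\
\tau=n^{-\beta/2},\qquad
\Gamma=2p^{-a},\qquad
Q=2^{s+2},\qquad
\Lambda=12\Gamma T,\qquad
M=\Lambda\Gamma Q.
\end{gather*}
Here $s$ will bound the number of rounds, $4b$ the size of a round, and $T$ the
number of fixed vertices. Since $r\le\ell^{1/3}$,
\begin{equation}\label{eq:sizes}
T=O\Big(\frac{r^2\log n}{\ell}\Big)=o(\log n),\quad
a=O(r^2),\quad
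M=2^{O(r^2)}T\le(\log n)^{1+o(1)}.
\end{equation}
In particular $K$, $M$, $2^T$ and $p^{-T}$ are all $n^{o(1)}$.

For a list $U$ of vertices, $N(U)$ is the set of their common neighbours, with
$N(\emptyset)=V$. We write $U+u$ for the list extended by $u$. For
$f\colon V\to[0,\infty)$ put
\[
\mu_U(f)=\frac{1}{p^{|U|}n}\sum_{v\in N(U)}f(v)
\qquad\text{and}\qquad
\nu_U(f)=\mu_U(f)+\tau .
\]
We identify a set with its indicator function.

A \emph{partial clique} is a partial map $\alpha$ from $[K]$ to $V$, defined on at
most $T$ indices, which sends distinct indices to adjacent vertices. We treat it
as a set of pairs, and write $\alpha+(j,v)$ for its extension to a new index $j$.
In $N(\alpha)$, $\mu_\alpha$ and $\nu_\alpha$ it stands for the list of its values.

\section{Random thresholds}\label{sec:thresholds}

We begin with the only consequence of uniformity that we use. Let
$f\colon V\to[0,1]$ and $|U|<T$. A vertex $u$ is \emph{exceptional for $(f,U)$} if
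\[
|\nu_{U+u}(f)-\nu_U(f)|>\frac{\nu_U(f)}{\log n}.
\]

\begin{lemma}\label{lem:exceptional}
At most $2n^{1-\beta}$ vertices are exceptional for $(f,U)$.
\end{lemma}

\begin{proof}
Let $|A|\ge n^{1-\beta}$. For a non-empty set $B$, the average of $\mu_u(B)$ over
$u\in A$ is $d(A,B)|B|/(pn)$. This differs from $\mu_\emptyset(B)=|B|/n$ by at most
$\mu_\emptyset(B)/\log n+n^{-\beta}/p$. Indeed, if $|B|\ge n^{1-\beta}$ we use
uniformity, and otherwise both numbers lie in $[0,n^{-\beta}/p]$.

The function $f\cdot\one_{N(U)}$ is an average of indicator functions of sets, so
the same estimate holds with this function in place of $B$. Multiply by
$p^{-|U|}$ and use $p^{-T}n^{-\beta}\le\tau/\log n$. We find that the average of
$\nu_{U+u}(f)$ over $u\in A$ is within $\nu_U(f)/\log n$ of $\nu_U(f)$. Hence
fewer than $n^{1-\beta}$ vertices are exceptional in each of the two directions.
\end{proof}

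Consequently, if $Z$ is the set of vertices which are exceptional for at least one
of $n^{o(1)}$ given pairs $(f,U)$, then
\begin{equation}\label{eq:rare}
\mu_\alpha(Z)\le n^{-\beta+o(1)}\qquad\text{for every partial clique }\alpha .
\end{equation}

\begin{corollary}\label{cor:steps}
Extend $U$ to a list $U'$ of length at most $T$, one vertex at a time. Call a step
exceptional if the new vertex is exceptional for $f$ and the list so far. If fewer
than $a$ steps are exceptional, then $\nu_{U'}(f)\le\Gamma\nu_U(f)$. If no step is
exceptional, then $\nu_{U'}(f)\ge\frac12\nu_U(f)$.
\end{corollary}

\begin{proof}
No step multiplies $\nu$ by more than $1/p$. Since $T=o(\log n)$, the steps which
are not exceptional together multiply it by $1\pm o(1)$.
\end{proof}

Let $h=16\log K/(\beta\log n)$. Let $X_1,\dots,X_K$ be independent geometric random
variables, with $\Pr[X_j\ge t]=(1-h)^t$ for $t=0,1,2,\dots$. The \emph{threshold}
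of index $j$ is
\[
\rho_j=n^{-\beta/4}\,2^{X_j}.
\]
The \emph{weight} of a partial clique $\alpha$ is
\[
W(\alpha)=m(\alpha)\prod_{j\in\dom\alpha}\frac{\Lambda}{\rho_j},
\qquad\text{where}\quad
m(\alpha)=n^{-|\alpha|}p^{-\binom{|\alpha|}2}.
\]
Thus $W(\emptyset)=1$, and if $|\alpha|<T$ and $j\notin\dom\alpha$ then
\begin{equation}\label{eq:step}
\sum_{v\in N(\alpha)}f(v)\,\frac{W(\alpha+(j,v))}{W(\alpha)}
=\frac{\Lambda}{\rho_j}\,\mu_\alpha(f).
\end{equation}

\paragraph{The closure procedure.}
The following procedure decides which indices are fixed at a box $R$. It builds a
partial clique by \emph{asking} for indices. A legal answer for index $j$ is any
vertex of $R_j$ which is adjacent to all previous answers. Put
$\theta_i=2^{s+3-i}$, so that $\theta_1=Q$ and $\theta_{s+1}=4$. We start with
$\alpha_0=\emptyset$. In round $i=1,2,\dots$ we compute
\[
J_i=\{\,j\notin\dom\alpha_{i-1} : \nu_{\alpha_{i-1}}(R_j)<\theta_i\rho_j\,\}
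\]
and apply the first of these rules that fits.
\begin{enumerate}
\item[(a)] If $J_i$ is empty, the procedure \emph{succeeds}.
\item[(b)] If $i=s+1$, it \emph{fails}.
\item[(c)] If $|J_i|>4b$, it selects the $b$ indices $j\in J_i$ with the smallest
ratios $\nu_{\alpha_{i-1}}(R_j)/\rho_j$, breaking ties by index. It asks for them
in increasing order, and then \emph{fails}.
\item[(d)] Otherwise it asks for all indices in $J_i$ in increasing order. The
answers extend $\alpha_{i-1}$ to $\alpha_i$, and round $i$ is \emph{complete}.
\end{enumerate}
At most $4bs+b$ questions are asked. If the procedure succeeds with the partial
clique $\alpha$, then
\begin{equation}\label{eq:success}
\nu_\alpha(R_j)\ge4\rho_j\qquad\text{for all }j\notin\dom\alpha .
\end{equation}

\paragraph{The tree of a clause.}
Let $C$ be a clause of the refutation and let $R=R^C$. We describe a process in two
phases, which covers all the ways in which the Adversary can be at $C$ and move on.
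The first phase is the closure procedure for $R$. If it fails, or if $C$ is an
initial clause, there is no second phase.

Otherwise $C$ was obtained by resolving on a variable with some index $j_0$, and
the second phase extends the partial clique from the first. When the current
partial clique is $\sigma$, to \emph{fetch} an index $j$ means the following. If
$j\in\dom\sigma$, we return $\sigma(j)$. If not, we ask for $j$ and return the
answer. Here the only legal answers are the first
$\lceil\rho_jp^{|\sigma|}n\rceil$ vertices of $R_j\cap N(\sigma)$ in a fixed order
of $V$, or all of them if there are fewer.

We first fetch $j_0$, and let $C'$ be the premise that Lemma~\ref{lem:box} gives for
the returned vertex. We then run the closure procedure for $R^{C'}$ from the
beginning, and answer each of its questions by fetching. By Lemma~\ref{lem:box}
these answers are legal for $R^{C'}$. The second phase ends when this run ends.

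Let $\tree_C$ be the tree whose nodes are the sequences of legal answers in this
process. At most $2(4bs+b)+1\le T$ questions are asked along any branch. We use the
same letter for a node and for its partial clique, and write $\sigma\preceq\alpha$
if $\sigma$ is $\alpha$ or an ancestor of $\alpha$.

A node $\sigma$ is \emph{open} if a question is pending at it. For an open node, let
$j_\sigma$ be the index asked for. We also define a set $B_\sigma$ and a node
$\sigma^\circ\preceq\sigma$. In the first phase $B_\sigma=R_{j_\sigma}$, and
$\sigma^\circ$ is the node at which the current round began. In the second phase
$B_\sigma$ is the set of legal answers, and $\sigma^\circ=\sigma$. In both phases
the children of $\sigma$ correspond to the vertices of $B_\sigma\cap N(\sigma)$, and
\begin{equation}\label{eq:small}
\nu_{\sigma^\circ}(B_\sigma)\le Q\rho_{j_\sigma}.
\end{equation}
In the first phase this holds by the definition of $J_i$. In the second, the left
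side is at most $\rho_{j_\sigma}+p^{-T}/n+\tau\le2\rho_{j_\sigma}$.

\begin{definition}
A node $\alpha$ of $\tree_C$ is \emph{tame} if
$\nu_\gamma(B_\sigma)\le\Gamma\nu_{\sigma^\circ}(B_\sigma)$ for every open
$\sigma\preceq\alpha$ and every $\gamma$ with
$\sigma^\circ\subseteq\gamma\subseteq\alpha$. It is \emph{wild} if it is not tame
but its parent is. It is a \emph{failure} if it is tame and the first phase ends at
it by rule (b) or (c).
\end{definition}

The root is tame, and so is every ancestor of a tame node. Hence every node which
is not tame is wild or has a wild ancestor. The Adversary will avoid all wild nodes
and failures. We now bound their weight.

\begin{lemma}\label{lem:tree}
Consider a rooted tree of depth at most $T$, whose edges carry non-negative numbers
and may be marked. Suppose that the numbers on the edges from any node to its
children add up to at most $M$, and those on the marked ones to at most $\tau$.
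Give each node the product of the numbers on its path from the root. Then these
products, summed over the nodes whose path has at least $a$ marked edges, add up to
at most $n^{-r-1+o(1)}$.
\end{lemma}

\begin{proof}
Fix the depth of the node and $a$ levels at which the path is marked. Summing level
by level gives at most $M^T\tau^a$. There are at most $(T+1)2^T=n^{o(1)}$ such
choices. Finally $M^T\le2^{2T\ell}$ by~\eqref{eq:sizes}, and
$\tau^a\le n^{-r-1}2^{-2T\ell}$ by the choice of $a$.
\end{proof}

\begin{lemma}\label{lem:wild}
For every choice of thresholds, the total weight of the wild nodes of all the trees
$\tree_C$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix $C$, and keep only the tame nodes of $\tree_C$ and their children. Put the
number $W(\sigma')/W(\sigma)$ on the edge from $\sigma$ to $\sigma'$. By
\eqref{eq:step}, tameness and \eqref{eq:small}, the numbers leaving any node add up
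to at most $\Lambda\Gamma Q=M$.

Mark an edge leaving $\sigma$ if its answer is exceptional for some $(B,\gamma)$,
where $\gamma\subseteq\sigma$, and $B$ is either a side of $R^C$ or the set attached
to $\sigma$ or to one of its ancestors. There are $n^{o(1)}$ such pairs. By
\eqref{eq:rare} and \eqref{eq:step}, the marked numbers leaving $\sigma$ add up to
at most $\Lambda n^{\beta/4}n^{-\beta+o(1)}\le\tau$.

Let $\alpha$ be wild, and let $\sigma$ and $\gamma$ show that it is not tame. Add the
vertices of $\gamma\setminus\sigma^\circ$ to $\sigma^\circ$ in the order in which
they were given. By Corollary~\ref{cor:steps}, at least $a$ of these steps are
exceptional for $B_\sigma$. Either $B_\sigma$ is a side of $R^C$, or
$\sigma^\circ=\sigma$ and all these answers were given at or below $\sigma$. In both
cases the corresponding edges are marked. So by Lemma~\ref{lem:tree} the wild nodes
of $\tree_C$ have weight at most $n^{-r-1+o(1)}$. There are at most $n^r$ clauses.
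\end{proof}

\begin{lemma}\label{lem:fail}
If $\epsilon$ is small enough, then the expected total weight of the failures of all
the trees $\tree_C$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix $C$ and let $R=R^C$. We first list the possible complete rounds in a way that
does not depend on the thresholds.

A \emph{history} of length $q$, where $0\le q\le s$, consists of disjoint non-empty
sets $J_1,\dots,J_q\subseteq[K]$, each of size at most $4b$, and a partial clique
$\alpha$ on their union with $\alpha(j)\in R_j$. Write $\alpha_i$ for the
restriction of $\alpha$ to $J_1\cup\dots\cup J_i$, and put
$\nu_{j,i}=\nu_{\alpha_{i-1}}(R_j)$ for $j\in[K]$ and $1\le i\le q+1$. Order
$\dom\alpha$ by rounds, and increasingly within each round. We also require that
\begin{equation}\label{eq:history}
\mu_\sigma(R_j)\le\Gamma\nu_{j,i}
\end{equation}
whenever $j\in J_i$ and $\sigma$ is the part of $\alpha$ that precedes $j$. A failure
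is tame, so the complete rounds leading to it form a history.

\medskip\noindent\emph{One history.}
Fix a history. Let $t_{j,i}$ be the least integer $t\ge0$ such that
$\nu_{j,i}<\theta_in^{-\beta/4}2^t$, and put
\[
\pi_{j,i}=\Pr[X_j\ge t_{j,i}],\qquad P_i=\sum_{j\in[K]}\pi_{j,i}.
\]
Given that $X_j\ge t_{j,i}$, the \emph{excess} $X_j-t_{j,i}$ has the original
distribution of $X_j$, and
\begin{equation}\label{eq:excess}
\nu_{j,i}/\rho_j\le Q\,2^{-(X_j-t_{j,i})}.
\end{equation}
Since $\E\,2^{-X_j}\le2h$, it follows that
\[
\E\Big[\one[X_j\ge t_{j,i}]\,\frac{\Lambda}{\rho_j}\Big]
\le\frac{2h\Lambda Q\,\pi_{j,i}}{\nu_{j,i}} .
\]

Say that the history \emph{occurs} if the procedure, given the answers in $\alpha$,
computes exactly the sets $J_1,\dots,J_q$ in its first $q$ rounds. This requires
$X_j\ge t_{j,i}$ for each $i\le q$ and $j\in J_i$. It also requires the event
$\mathcal E$ that $X_j<t_{j,i}$ for all $j\notin\dom\alpha$ and all $i\le q$. For
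each $i\le q$ we have $\Pr[\mathcal E]\le\exp(T-P_i)$. As $q\le s$, this gives
$\Pr[\mathcal E]\le\exp(T-\frac1s\sum_{i\le q}P_i)$.

Define the \emph{value} of the history to be
\[
\mathrm{val}=m(\alpha)\prod_{i=1}^q\Big(e^{-P_i/(2s)}
\prod_{j\in J_i}\frac{2h\Lambda Q\,\pi_{j,i}}{\nu_{j,i}}\Big).
\]
Let $D\ge0$ be any function of the variables $X_j$ with $j\notin\dom\alpha$. By
independence, and the Cauchy--Schwarz inequality applied to $\one_{\mathcal E}D$,
\begin{equation}\label{eq:onehistory}
\E\big[\one[\text{the history occurs}]\;W(\alpha)\,D\big]
\le e^T\cdot\mathrm{val}\cdot(\E D^2)^{1/2}.
\end{equation}

\medskip\noindent\emph{Summing the values.}
Fix a history of length $i-1$. It determines the numbers $\nu_{j,i}$, $\pi_{j,i}$
and $P_i$. Consider its extensions by one round. For a given set $J_i$, sum over the
answers one at a time, starting from the last. By~\eqref{eq:history}, index $j$
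contributes a factor of at most $2h\Lambda Q\Gamma\pi_{j,i}=2hM\pi_{j,i}$. Put
$\lambda=1+4shM$. Then the total value of the extensions, divided by the value of
the history, is at most
\[
e^{-P_i/(2s)}\sum_{k=1}^{4b}\frac{(2hMP_i)^k}{k!}
\;\le\;\lambda^{4b}\,e^{-P_i/(2s)}\sum_{k\ge0}\frac{(P_i/(2s))^k}{k!}
\;=\;\lambda^{4b}.
\]

Call a round \emph{exceptional} if one of its answers is exceptional for some
$(R_{j'},\sigma)$, where $j'\in[K]$ and $\sigma$ consists of all the answers that
precede it. Suppose that we count only the extensions by an exceptional round. There
are at most $4b$ positions for the exceptional answer. At that position
\eqref{eq:rare} and $\nu_{j,i}\ge\tau$ let us replace the factor $\Gamma\ge1$ by
$n^{-\beta/2+o(1)}$. So the bound improves to $\lambda^{4b}n^{-\beta/3}$.

\medskip\noindent\emph{Failures by rule (b).}
Here $J_1,\dots,J_{s+1}$ are all non-empty. If $i\le s$ and $j\in J_{i+1}$, then $j$
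was not selected in round $i$, so
\[
\nu_{\alpha_{i-1}}(R_j)\ge\theta_i\rho_j=2\theta_{i+1}\rho_j>2\nu_{\alpha_i}(R_j).
\]
By Corollary~\ref{cor:steps}, round $i$ is exceptional. This holds for all $s$
complete rounds. By~\eqref{eq:onehistory} with $D=1$, these failures have expected
weight at most
\[
e^T\lambda^{4bs}n^{-\beta s/3}\le(e\lambda)^Tn^{-3r}.
\]

\medskip\noindent\emph{Failures by rule (c).}
Such a failure extends a history of length $q<s$. Fix this history, and let
$J=\{j\notin\dom\alpha:X_j\ge t_{j,q+1}\}$. If $|J|\le4b$, put $D=0$. Otherwise let
$D$ be the product of $\Lambda\Gamma\nu_{j,q+1}/\rho_j$ over the $b$ indices selected
by rule~(c). By~\eqref{eq:step} and tameness, if the history occurs then the failures
in round $q+1$ which extend it have total weight at most $W(\alpha)D$.

Condition on the set $J$, with $|J|>4b$. The excesses of its members are independent
and geometric. Let $\Delta=\lceil2\ell\rceil$. By~\eqref{eq:excess} we always have
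$D\le M^b$, and if at least $b$ excesses are at least $\Delta$ then
$D\le(M2^{-\Delta})^b$. If there are fewer such excesses, then at least $3b$ of the
first $4b$ members of $J$ have excess less than $\Delta$. This has probability at
most $2^{4b}(\Delta h)^{3b}$. Since $M\le(\log n)^{1+o(1)}$ and
$h=O((\log n)^{-9/10})$,
\[
\E D^2\le(M^22^{-2\Delta})^b+(16M^2\Delta^3h^3)^b\le(\log n)^{-b/2}\le n^{-6r}.
\]
The histories of length less than $s$ have total value at most $s\lambda^T$. So
by~\eqref{eq:onehistory} these failures have expected weight at most
$s(e\lambda)^Tn^{-3r}$.

\medskip\noindent\emph{Choosing $\epsilon$.}
We have $hT=O(\log K)$. Therefore, by~\eqref{eq:sizes} and the assumptions on $r$
and $K$,
\[
\log(e\lambda)=O(\log\log K+r^2)=O(\epsilon\ell/r).
\]
Hence $T\log(e\lambda)=O(\epsilon r\log n)$, and we can choose $\epsilon$, depending
only on $\beta$, so that $(e\lambda)^T\le n^r$. Summing over at most $n^r$ clauses,
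the expected weight of all failures is at most $(s+1)n^{-r}=o(1)$.
\end{proof}

We have $\Pr[X_j>\frac\beta8\log n]\le e^{-2\log K}\le K^{-2}$. So with probability
at least $\frac12$, every threshold is at most $n^{-\beta/8}\le1/Q$. Let
$\mathcal F$ be the set of partial cliques of the wild nodes and failures of all the
trees. By Lemmas~\ref{lem:wild} and~\ref{lem:fail} and Markov's inequality, we can
fix the thresholds, for the rest of the paper, in such a way that
\begin{equation}\label{eq:fixed}
Q\rho_j\le1\ \text{ for all }j
\qquad\text{and}\qquad
\sum_{\alpha\in\mathcal F}W(\alpha)\le\tfrac18 .
\end{equation}

\section{Lower bounds for uniform graphs}\label{sec:lower}

We will build a function $Y$ on partial cliques which measures how close each one is
to $\mathcal F$. The Adversary does not know which of his vertices will be released,
so in position $\alpha$ he has to keep $Y(\gamma)$ small for every
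$\gamma\subseteq\alpha$. It is easy to bound the average of $Y(\gamma+(j,v))$ over
$v\in N(\gamma)$. But he must choose $v$ from the much smaller set $N(\alpha)$. The
next lemma shows that the vertices of $\alpha\setminus\gamma$ rarely distort such an
average.

\begin{lemma}\label{lem:distort}
Fix a clause $C$, a partial clique $\gamma$ and a function $f\colon V\to[0,1]$. The
tame nodes $\alpha$ of $\tree_C$ such that $\gamma\subseteq\alpha$ and
$\nu_{\alpha\setminus\gamma}(f)>\Gamma\nu_\emptyset(f)$ have total weight at most
$n^{-r-1+o(1)}\,W(\gamma)$.
\end{lemma}

\begin{proof}
Keep only the nodes $\sigma$ such that $\sigma\preceq\alpha$ for some tame node
$\alpha\supseteq\gamma$. For each of them $\sigma\cup\gamma$ is a partial clique. Put
the number $W(\sigma'\cup\gamma)/W(\sigma\cup\gamma)$ on the edge from $\sigma$ to
$\sigma'$. The product along the path to a node $\alpha\supseteq\gamma$ is then
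$W(\alpha)/W(\gamma)$.

Let $\sigma$ be open and let $j=j_\sigma$. If $j\in\dom\gamma$, then only one edge
leaves $\sigma$, and its number is $1$. Otherwise, by~\eqref{eq:step}, the numbers
leaving $\sigma$ add up to at most
$(\Lambda/\rho_j)\,\mu_{\sigma\cup\gamma}(B_\sigma)$. There is a tame node
$\alpha\succeq\sigma$ with $\sigma^\circ\subseteq\sigma\cup\gamma\subseteq\alpha$. So
by tameness and~\eqref{eq:small} this sum is at most $M$.

Mark an edge leaving $\sigma$ if $j_\sigma\notin\dom\gamma$ and its answer is
exceptional for $(f,\sigma\setminus\gamma)$. By~\eqref{eq:rare}, the marked numbers
leaving a node add up to at most $\Lambda n^{\beta/4}n^{-\beta+o(1)}\le\tau$. By
Corollary~\ref{cor:steps}, each node described in the statement has at least $a$
marked edges on its path. Now apply Lemma~\ref{lem:tree}.
\end{proof}

\begin{lemma}\label{lem:potential}
There is a non-negative function $Y$ on partial cliques such that, with
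$\Phi(\alpha)=\sum_{\gamma\subseteq\alpha}Y(\gamma)$, the following hold.
\begin{enumerate}
\item $Y(\emptyset)\le\frac14$, and $Y(\alpha)\ge1$ for every $\alpha\in\mathcal F$.
\item Let $\alpha$ be a tame open node of some $\tree_C$, and let $j=j_\alpha$. Then
there is a set $Z$ of at most $2^T\tau n$ vertices such that
\[
\frac1{p^{|\alpha|}n}\sum_{v\in N(\alpha)\setminus Z}
\big(\Phi(\alpha+(j,v))-\Phi(\alpha)\big)
\le\frac{3\Gamma\rho_j}{\Lambda}\,\Phi(\alpha).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a non-negative function $y$ on partial cliques, define
\[
\|y\|=\sum_\alpha W(\alpha)y(\alpha)
\qquad\text{and}\qquad
\hat y(\gamma)=\frac1{W(\gamma)}\sum_{\alpha\supseteq\gamma}W(\alpha)y(\alpha).
\]
Then $\hat y\ge y$, $\hat y(\emptyset)=\|y\|$ and $\|\hat y\|\le2^T\|y\|$. We will
take $Y=\hat y$ for a suitable $y$.

Let $|\gamma|<T$ and $j\notin\dom\gamma$. Put
$g_{\gamma,j}(v)=p^{-|\gamma|}\,\hat y(\gamma+(j,v))$ for $v\in N(\gamma)$, and
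$g_{\gamma,j}(v)=0$ for other $v$. Let $e_{\gamma,j}=\mu_\emptyset(g_{\gamma,j})$ be
the mean of this function over $V$. A partial clique contains $\gamma+(j,v)$ for at
most one $v$, so~\eqref{eq:step} gives
\begin{equation}\label{eq:mean}
\frac{\Lambda}{\rho_j}\,e_{\gamma,j}\le\hat y(\gamma).
\end{equation}
We truncate $g_{\gamma,j}$ by setting
$\bar g_{\gamma,j}=\min(g_{\gamma,j},\,e_{\gamma,j}/\tau)$.

For a tame open node $\alpha$ with $j=j_\alpha$, define its \emph{surplus} to be
\begin{equation}\label{eq:surplus}
\frac{\Lambda}{\rho_j}\sum_{\gamma\subseteq\alpha}
\max\big(0,\ \mu_{\alpha\setminus\gamma}(\bar g_{\gamma,j})-2\Gamma e_{\gamma,j}\big).
\end{equation}
For a partial clique $\alpha$, let $S_y(\alpha)$ be the sum of the surpluses of all
tame open nodes, in all the trees, whose partial clique is $\alpha$. The map
$y\mapsto S_y$ is continuous. We claim that $\|S_y\|\le\frac12\|y\|$.

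Fix $C$, $\gamma$ and $j$. If $e_{\gamma,j}=0$, the corresponding terms
of~\eqref{eq:surplus} vanish. Otherwise let $f=\tau\bar g_{\gamma,j}/e_{\gamma,j}$.
This function takes values in $[0,1]$, and $\nu_\emptyset(f)\le2\tau$. If the term of
a node $\alpha$ is positive, then
$\mu_{\alpha\setminus\gamma}(f)>2\Gamma\tau\ge\Gamma\nu_\emptyset(f)$. By
Lemma~\ref{lem:distort}, the nodes of $\tree_C$ with a positive term have total
weight at most $n^{-r-1+o(1)}W(\gamma)$. Each term, including the factor
$\Lambda/\rho_j$, is at most
$(\Lambda/\rho_j)\,p^{-T}e_{\gamma,j}\le p^{-T}\hat y(\gamma)$. Summing over $C$, $j$
and $\gamma$ gives
\[
\|S_y\|\le n^r\cdot K\cdot n^{-r-1+o(1)}\cdot p^{-T}\|\hat y\|
\le n^{-1+o(1)}\|y\|,
\]
which proves the claim.

By~\eqref{eq:fixed} we have $\|\one_{\mathcal F}\|\le\frac18$. So the continuous map
$y\mapsto\one_{\mathcal F}+S_y$ sends the compact convex set
$\{y\ge0:\|y\|\le\frac14\}$ into itself. By Brouwer's theorem it has a fixed point
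$y$. Let $Y=\hat y$. Item 1 is immediate.

For item 2, let $Z$ be the set of vertices $v$ such that
$g_{\gamma,j}(v)\ne\bar g_{\gamma,j}(v)$ for some $\gamma\subseteq\alpha$. By Markov's
inequality $|Z|\le2^T\tau n$. We have
\begin{equation}\label{eq:increment}
\Phi(\alpha+(j,v))-\Phi(\alpha)=\sum_{\gamma\subseteq\alpha}Y(\gamma+(j,v)).
\end{equation}
Hence the left side in item 2 is at most
\[
\sum_{\gamma\subseteq\alpha}\mu_{\alpha\setminus\gamma}(\bar g_{\gamma,j})
\le2\Gamma\sum_{\gamma\subseteq\alpha}e_{\gamma,j}+\frac{\rho_j}{\Lambda}S_y(\alpha)
\le\frac{\rho_j}{\Lambda}(2\Gamma+1)\,\Phi(\alpha).
\]
The last step uses~\eqref{eq:mean} and
$S_y(\alpha)\le y(\alpha)\le Y(\alpha)\le\Phi(\alpha)$.
\end{proof}

\begin{definition}
A partial clique is \emph{safe} if it can be built from $\emptyset$, one pair at a
time, in such a way that each step increases $\Phi$ by at most $1/(2T)$.
\end{definition}

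The increase in~\eqref{eq:increment} can only become smaller when pairs are removed
from $\alpha$. Therefore \emph{every subset of a safe partial clique is safe}. This
is why the length of the Adversary's walk does not matter: when a vertex is
released, the increase charged to it disappears as well.

A safe $\alpha$ has $\Phi(\alpha)\le\frac14+\frac12<1$, so no subset of it belongs to
$\mathcal F$. In particular, a node whose partial clique is safe is tame and is not
a failure.

\begin{lemma}\label{lem:extend}
Let $\sigma$ be a safe open node of $\tree_C$, let $j=j_\sigma$, and suppose that
$\mu_\sigma(B_\sigma)\ge\rho_j$. Then there is $v\in B_\sigma\cap N(\sigma)$ such
that $\sigma+(j,v)$ is safe and $v$ is not exceptional for any $(R^C_i,\sigma)$,
$i\in[K]$.
\end{lemma}

\begin{proof}
The node $\sigma$ is tame, so Lemma~\ref{lem:potential} provides a set $Z$. Remove
from $B_\sigma$ the vertices of $Z$ and the exceptional vertices. This lowers
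$\mu_\sigma(B_\sigma)$ by at most $p^{-T}2^T\tau+n^{-\beta+o(1)}$, which is less than
$\frac12n^{-\beta/4}\le\frac12\rho_j$. By averaging, one of the remaining vertices
$v\in N(\sigma)$ satisfies
\[
\Phi(\sigma+(j,v))-\Phi(\sigma)\le\frac{6\Gamma}{\Lambda}\,\Phi(\sigma)\le\frac1{2T}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a clause $C$ of the refutation \emph{good} if the closure procedure for $R^C$
can succeed with a safe partial clique. The empty clause is good. Indeed its sides
are all equal to $V$, and $\nu_\emptyset(V)>1\ge Q\rho_j$ by~\eqref{eq:fixed}, so the
procedure succeeds at once with the empty partial clique. We show that every good
clause is a resolvent with a good premise. Applied to the first good clause of the
refutation, this is a contradiction.

Let $C$ be good, as witnessed by $\alpha$, and let $R=R^C$. If $j\in\dom\alpha$ then
$\alpha(j)\in R_j$. If $j\notin\dom\alpha$ then $\mu_\alpha(R_j)\ge3\rho_j$
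by~\eqref{eq:success}, so $|R_j|\ge3\rho_jp^Tn>1$. Thus no side is empty, and any two
sides of size one consist of adjacent vertices. It follows that $C$ is not an initial
clause.

Starting from the node $\alpha$ of $\tree_C$, we go through the second phase and
choose each new vertex by Lemma~\ref{lem:extend}. To see that the lemma applies,
suppose that we have reached a safe open node $\sigma$, and let $j=j_\sigma$. None of
the vertices added since $\alpha$ was exceptional for $R_j$. So
Corollary~\ref{cor:steps} and~\eqref{eq:success} give $\nu_\sigma(R_j)\ge2\rho_j$, and
hence $\mu_\sigma(R_j)\ge\rho_j$. Therefore $B_\sigma$ has its full size
$\lceil\rho_jp^{|\sigma|}n\rceil$, and $\mu_\sigma(B_\sigma)\ge\rho_j$.

We thus reach the end of the second phase with a safe partial clique $\alpha^*$.
During this phase we have run the closure procedure to its end for a premise $C'$ of
$C$, and its answers form a subset $\alpha'$ of $\alpha^*$. So $\alpha'$ is a node of
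$\tree_{C'}$ at which the first phase ends. It is safe, so it is tame and is not a
failure. Hence the procedure has succeeded, and $C'$ is good.
\end{proof}

\end{document}
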